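# On the uniqueness of weak solutions of the mKdV equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that distributional solutions of the focusing and defocusing mKdV equations are determined by their initial data, provided their $L^2$ norms on unit intervals stay bounded. No decay, periodicity or further regularity is assumed. It follows that mKdV is unconditionally wellposed in $H^s$, on the circle and on the line, in the optimal range $s\ge 1/6$. On the circle we also show that weak solutions conserve the $L^2$ norm, so that none exists for data outside $L^2$. In the defocusing case this is proved for solutions with bounded primitive. The uniqueness theorem extends to the KdV and cubic NLS equations. The proof solves the Lax pair of a weak solution and applies a Liouville theorem, in the spectral parameter, to the quotient of two fundamental solutions.

## 1 Introduction

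This paper concerns real valued solutions of the modified Korteweg–de Vries (mKdV) equation
$$\partial_tu=-\partial_x^3u+2\sigma\,\partial_x(u^3),\qquad x\in\mathbb R, \tag{1.1}$$
which is defocusing for $\sigma=1$ and focusing for $\sigma=-1$. Functions on $\mathbb T=\mathbb R/\mathbb Z$ are regarded as periodic functions on $\mathbb R$.

A *weak solution* on a time interval $I$ is a function which is in $L^3$ on compact subsets of $I\times\mathbb R$ and satisfies (1.1) in the sense of distributions. It has a representative which is continuous from $I$ to $\mathcal D'(\mathbb R)$. We always use this representative, so $u(t)$ is defined for every $t\in I$. We write $L^2_{\rm ul}$ for the space with norm $\sup_x\|f\|_{L^2(x,x+1)}$.

At low regularity, solutions of (1.1) are usually defined as limits of smooth solutions. In this sense Kappeler and Topalov [14] solved the defocusing equation in $L^2(\mathbb T)$. Kappeler and Molnar [13] showed that its solution map has no continuous extension to data in $\mathcal F\ell^p\setminus L^2$, $2<p<\infty$, where $\mathcal F\ell^p$ is the space of periodic distributions with Fourier coefficients in $\ell^p$. This leaves two questions about the equation itself. Does it have other solutions for data in $L^2$? Does it have any solution for data outside $L^2$?

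**Theorem 1.1.** *Let $\sigma=\pm1$. Two weak solutions of (1.1) on $[0,T]$ which belong to $L^\infty([0,T],L^2_{\rm ul})$ and agree at $t=0$ are equal.*

The theorem covers periodic, decaying, steplike and merely bounded solutions at once.

**Corollary 1.2.** *Let $X=\mathbb T$ or $\mathbb R$, and $s\ge1/6$. For every $u_0\in H^s(X)$ and $T>0$, equation (1.1) has exactly one weak solution in $L^\infty([0,T],H^s(X))$ with initial datum $u_0$. It belongs to $C([0,T],H^s(X))$ and depends continuously on $u_0$.*

The exponent $1/6$ is optimal. For $s<1/6$ the cube of an $H^s$ function need not be integrable. If the cube is defined by absolutely convergent Fourier series instead, uniqueness on the circle fails for every $s<1/6$ (Appendix B).

On the circle the $L^2$ bound is itself a consequence of the equation.

**Theorem 1.3.** *Let $u$ be a $1$-periodic weak solution of (1.1) on an open interval $I$. If $\sigma=1$, assume that $\int_0^xu(t,y)\,dy$ is essentially bounded on compact subsets of $I\times\mathbb R$. Then $u\in C(I,L^2(\mathbb T))$, the norm $\|u(t)\|_{L^2(\mathbb T)}$ is constant, and $u$ is determined by its value at any one time. In particular, $u(t)$ cannot converge in $\mathcal D'$, at an endpoint of $I$, to a distribution outside $L^2(\mathbb T)$.*

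The assumption for $\sigma=1$ holds if $u(t)$ is locally bounded in $\mathcal F\ell^p$ with $p<\infty$, in $H^s$ with $s>-1/2$, or in the space of measures. We do not know whether it can be removed.

Molinet [19] constructed, for either sign and every datum in $L^2(\mathbb T)$, a global weak solution which is weakly continuous in $L^2$. Hence, in the class of Theorem 1.3, *the periodic Cauchy problem has a solution if and only if the datum is in $L^2$, and the solution is then unique.* For the focusing equation this class consists of all weak solutions.

**Theorem 1.4.** *Distributional solutions in $L^\infty([0,T],L^2_{\rm ul})$ are also determined by their initial data for*

(i) *the cubic NLS equation $i\partial_tu=-\partial_x^2u+2\sigma|u|^2u$, with $u$ complex valued and in $L^3$ on compact subsets of $[0,T]\times\mathbb R$;*

(ii) *the KdV equation $\partial_tq=-\partial_x^3q+3\partial_x(q^2)$, with $q$ real valued.*

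**Related results.** For both signs, the solution map of (1.1) extends continuously from smooth data to a map $H^s\to C([-T,T],H^s)$, for $s\ge0$ on the circle [7, 9, 14] and for $s>-1/2$ on the line [12].

Uniqueness without auxiliary function spaces, which Kato [15] called unconditional, was known only at higher regularity. On the circle it was proved for $s\ge1/2$ by Kwon and Oh [16], and for $s\ge1/3$ by Molinet, Pilod and Vento [20]. On the line, Kwon, Oh and Yoon [17] obtained $s>1/4$. Below $L^2(\mathbb T)$, the illposedness results of [13, 19] concern continuity of the solution map, and Schippa [23] has a nonexistence result conditional on conjectured Strichartz estimates.

For KdV, unconditional uniqueness is known in $L^2(\mathbb R)$ [25], in $L^2(\mathbb T)$ [1], and for bounded solutions [5]. For cubic NLS it is known in $H^{1/6}$ [11, 17]. These classes are all contained in those of Theorem 1.4.

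The construction in Appendix B follows Christ [6]. Nonuniqueness in the same range was obtained in [10], and we include a short proof only for completeness.

**Method of proof.** Call a weak solution on $[0,T]$ *admissible* if

(A1) $\ \sup_x\int_0^T\!\int_x^{x+1}u^2\,dy\,dt<\infty$;

(A2) $\ \big|\int_y^xu(t,x')\,dx'\big|\le\omega(|x-y|)$ for a.e. $t$ and all $x,y$, where $\omega$ is finite and nondecreasing with $\omega(0+)=0$.

Weak solutions in $L^\infty([0,T],L^2_{\rm ul})$ are admissible. So Theorem 1.1 is a special case of the following result.

**Theorem 1.5.** *Two admissible weak solutions of (1.1) with the same initial datum are equal.*

Condition (A2) holds in $L^\infty([0,T],H^s(\mathbb R))$ for every $s>-1/2$. By the local smoothing estimate of [12], the real solutions constructed there are weak solutions satisfying (A1). Theorem 1.5 therefore characterizes them, throughout the subcritical range, without reference to smooth approximations.

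The proof has three parts.

1. We mollify the equation, as in [8]. The error is the derivative of a function which is small in $L^1$. This derivative can be absorbed into the Lax pair. As a result, an admissible solution has a fundamental solution $\Psi(t,x,z)$ which is entire of order at most three in the spectral parameter $z$.
2. The matrix $\Psi$ transports Weyl solutions. An exact identity determines the logarithm of their size up to $o(|z|)$ in terms of the initial datum.
3. For two solutions with the same datum, $\Psi\tilde\Psi^{-1}$ therefore has exponential type zero. We show that it is constant.

For classical solutions, the evolution of Weyl functions is well known [21, 22] and has been used for reflectionless data [3, 18]. The gauge transformation (2.2) goes back to [24]. The use of a Liouville theorem is modelled on the uniqueness of Baker–Akhiezer functions and on Bennewitz's proof of the Borg–Marchenko theorem [2].

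## 2 Preliminaries

Matrices carry the operator norm. We set
$$D=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad J=\begin{pmatrix}0&1\\\sigma&0\end{pmatrix},\qquad\text{so that}\quad DJ=-JD,\quad J^2=\sigma\,\mathrm{Id}.$$

**The Zakharov–Shabat system.** Let $v:\mathbb R\to\mathbb R$ be continuous and $z\in\mathbb C$. We say that $\psi$ solves
$$\partial_x\psi=(zD+v'J)\psi \tag{2.1}$$
if $\varphi=e^{-vJ}\psi$ is $C^1$ and
$$\partial_x\varphi=zDe^{2vJ}\varphi. \tag{2.2}$$
This notion is unchanged when a constant is added to $v$, and it is the usual one when $v'\in L^1_{\rm loc}$.

The transfer matrix $Y(x,y)$ is defined by $\psi(x)=Y(x,y)\psi(y)$. It is entire in $z$, has determinant one, and depends continuously on $v$ for locally uniform convergence. For $|x-y|\le1$ it is bounded in terms of $z$ and the oscillation of $v$ between $x$ and $y$. If $\sigma=-1$, then $e^{vJ}$ is a rotation, so $\|Y(x,y)\|\le e^{|z||x-y|}$ for every $v$.

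Suppose $v$ has modulus of continuity $\omega$. Normalizing $v(y)=0$ and applying Gronwall's inequality to (2.2) gives
$$\|Y(x,y)-e^{z(x-y)D}\|\le C\,\omega(|x-y|)\,e^{C|z||x-y|},\qquad|x-y|\le1, \tag{2.3}$$
with $C$ depending only on $\omega(1)$.

A nonzero solution $\psi=(\psi_1,\psi_2)^T$ of (2.1) is a *left Weyl solution* if it is in $L^2(-\infty,0)$, and a *right Weyl solution* if it is in $L^2(0,\infty)$. Put
$$\Sigma=\{z:\ |\arg z|\le2\pi/5,\ |z|\ge r_0\}.$$

**Lemma 2.1.** *Let $v$ have modulus of continuity $\omega$, and let $r_0$ be large depending only on $\omega$.*

(i) *For $z\in\Sigma$, left and right Weyl solutions exist. Every left one satisfies $|\psi_2|\le\frac12|\psi_1|$ on $\mathbb R$, and every right one satisfies $|\psi_1|\le\frac12|\psi_2|$.*

(ii) *If $\sigma=1$ and $\operatorname{Re}z>0$, left Weyl solutions exist, and each satisfies $|\psi_2|\le|\psi_1|$ on $\mathbb R$.*

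*Proof.* (i) Let $h=2/\operatorname{Re}z$, so $|z|h\le7$. By (2.3), $Y(x,y)$ is bounded for $|x-y|\le h$, and for large $r_0$
$$\|Y(x\pm h,x)-e^{\pm zhD}\|\le\tfrac1{10}.$$
If $|\xi_2|\le2|\xi_1|$, then $\xi'=Y(x+h,x)\xi$ therefore satisfies $|\xi_1'|\ge7|\xi_1|$ and $|\xi_2'|\le|\xi_1|$. So a nonzero solution with $|\psi_2|\le2|\psi_1|$ at one point grows exponentially at $+\infty$. This proves the inequality for right Weyl solutions.

A solution with $\psi_2(-nh)=0$ and $|\psi(0)|=1$ satisfies $|\psi(-kh)|\le3\cdot7^{-k}$ for $0\le k\le n$. A subsequential limit as $n\to\infty$ is a left Weyl solution. The other two claims follow by reversing the direction and exchanging the components.

(ii) The function $Q=|\psi_1|^2-|\psi_2|^2$ satisfies $Q'=2\operatorname{Re}z\,|\psi|^2$. This is a direct computation for smooth $v$ and follows in general by approximation. If $Q(x_0)<0$, then $|\psi|^2\ge-Q(x_0)>0$ on $(-\infty,x_0]$, so $\psi$ is not a left Weyl solution. For existence, take solutions with $Q(-n)=0$ and $|\psi(0)|=1$. They satisfy $2\operatorname{Re}z\int_{-n}^0|\psi|^2\le1$, and we pass to a subsequential limit. ∎

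If $f=v'\in L^1_{\rm loc}$ and $\psi_1\ne0$, the quotient $m=\psi_2/\psi_1$ satisfies
$$\partial_x\log\psi_1=z+fm,\qquad \partial_xm=f(\sigma-m^2)-2zm. \tag{2.4}$$
When $|m|\le1$, integrating the second equation over $[x-1,x]$ gives
$$|m(x)|\le e^{-2\operatorname{Re}z}+2\int_{x-1}^xe^{-2(x-y)\operatorname{Re}z}|f(y)|\,dy. \tag{2.5}$$

**Mollification.** Fix an even function $0\le\phi\in C_c^\infty(-1,1)$ with integral one, and let $\phi_\varepsilon=\varepsilon^{-1}\phi(\cdot/\varepsilon)$. For a weak solution $u$ on $[0,T]$, let $u_\varepsilon=\phi_\varepsilon*u$, with convolution in $x$. This function is absolutely continuous in $t$ with values in $C^r([-L,L])$ for all $r$ and $L$. It satisfies
$$\partial_tu_\varepsilon=\partial_xp_\varepsilon,\qquad p_\varepsilon=-\partial_x^2u_\varepsilon+2\sigma u_\varepsilon^3+E_\varepsilon,\qquad E_\varepsilon=2\sigma\big(\phi_\varepsilon*(u^3)-u_\varepsilon^3\big).$$
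Since $u_\varepsilon\to u$ locally in $L^3$,
$$E_\varepsilon\to0\quad\text{in }L^1([0,T]\times[-L,L])\text{ for every }L. \tag{2.6}$$

We use the Lax pair of mKdV with the exact flux $p_\varepsilon$ inserted:
$$U_\varepsilon=zD+u_\varepsilon J,\qquad V_\varepsilon=(-4z^3+2\sigma zu_\varepsilon^2)D+(p_\varepsilon-4z^2u_\varepsilon)J-2z(\partial_xu_\varepsilon)DJ.$$
From $[D,J]=2DJ$, $[D,DJ]=2J$ and $[J,DJ]=-2\sigma D$ one obtains
$$\partial_tU_\varepsilon-\partial_xV_\varepsilon+[U_\varepsilon,V_\varepsilon]=2zE_\varepsilon DJ.$$
No derivative of $E_\varepsilon$ appears on the right.

Let $Y_\varepsilon$ be the transfer matrix of $U_\varepsilon$ at time $t$. Variation of constants gives
$$\partial_tY_\varepsilon(x,0)=\big(V_\varepsilon(x)+R_\varepsilon(x)\big)Y_\varepsilon(x,0)-Y_\varepsilon(x,0)V_\varepsilon(0), \tag{2.7}$$
where
$$R_\varepsilon(x)=2z\int_0^xE_\varepsilon(y)\,Y_\varepsilon(x,y)\,DJ\,Y_\varepsilon(y,x)\,dy.$$
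Finally, define $w_\varepsilon$ by $\partial_xw_\varepsilon=u_\varepsilon$, $\partial_tw_\varepsilon=p_\varepsilon$ and $w_\varepsilon(0,0)=0$.

**Lemma 2.2.** *Let $u$ be admissible. Then $w_\varepsilon$ converges uniformly on $[0,T]\times\mathbb R$ to a continuous function $w$. For every $t$, $w(t,\cdot)$ is a primitive of $u(t)$ with modulus of continuity $\omega$. If $\sigma=1$, then $w(t,x)-w(0,x)$ is bounded.*

*Proof.* By (A2), for a.e. $t$ and then by continuity for all $t$,
$$\Big|\int_y^xu_\varepsilon\Big|\le\omega(|x-y|),\qquad\Big|\int_y^x(u_\varepsilon-u_{\varepsilon'})\Big|\le2\omega(\varepsilon)+2\omega(\varepsilon').$$
So $w_\varepsilon(t,x)-w_\varepsilon(t,y)$ converges uniformly. Moreover, $\frac d{dt}\int\phi w_\varepsilon\,dx=\int\phi p_\varepsilon\,dx$ converges in $L^1(0,T)$. This proves the first two assertions.

For $\sigma=1$ a direct computation gives
$$\partial_te^{2w_\varepsilon}=-\partial_x^3e^{2w_\varepsilon}+6\,\partial_x(u_\varepsilon^2e^{2w_\varepsilon})+2E_\varepsilon e^{2w_\varepsilon}.$$
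Test with $\phi(\cdot-x_0)$ and let $\varepsilon\to0$. The function $g(t)=\int\phi(x-x_0)e^{2w(t,x)}dx$ is comparable to $e^{2w(t,x)}$ for $|x-x_0|\le1$. Hence
$$|g'|\le C\Big(1+\int_{x_0-1}^{x_0+1}u^2\,dx\Big)g,$$
with $C$ independent of $x_0$. The last assertion follows from (A1). ∎

For admissible $u$, the matrices $Y_\varepsilon$ thus converge locally uniformly in all variables. By (2.6),
$$\int_0^T\sup_{|x|,|z|\le L}\|R_\varepsilon\|\,dt\to0\qquad\text{for every }L. \tag{2.8}$$

## 3 The fundamental solution $\Psi$

In Sections 3 and 4, $u$ is admissible. Define $\Psi_\varepsilon(t,x,z)$ by solving $\partial_t\Psi_\varepsilon=V_\varepsilon\Psi_\varepsilon$ along $x=0$, with $\Psi_\varepsilon(0,0,z)=\mathrm{Id}$, and then setting $\Psi_\varepsilon(t,x,z)=Y_\varepsilon(x,0)\Psi_\varepsilon(t,0,z)$. By (2.7),
$$\partial_x\Psi_\varepsilon=U_\varepsilon\Psi_\varepsilon,\qquad\partial_t\Psi_\varepsilon=(V_\varepsilon+R_\varepsilon)\Psi_\varepsilon. \tag{3.1}$$

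**Proposition 3.1.** *Along a sequence $\varepsilon\to0$, $\Psi_\varepsilon$ converges locally uniformly on $[0,T]\times\mathbb R\times\mathbb C$. The limit $\Psi$ is entire in $z$ and has the following properties.*

(i) *$\Psi(0,0,z)=\mathrm{Id}$, $\det\Psi=1$, and $\Psi(t,\cdot,z)$ solves (2.1) with $v=w(t,\cdot)$.*

(ii) *$\Psi(t,x,-z)=J\Psi(t,x,z)J^{-1}$ and $\Psi(t,x,\bar z)=\overline{\Psi(t,x,z)}$.*

(iii) *$\|\Psi(t,x,z)\Psi(0,x,z)^{-1}\|\le e^{C(1+|z|)^3}$, with $C$ independent of $t,x,z$.*

*Proof.* Fix $x_0$ and $\Lambda\ge1$, and let $|z|\le\Lambda$. Put
$$v=w_\varepsilon-w_\varepsilon(0,x_0),\qquad A=De^{2vJ},\qquad\Phi=e^{-vJ}\Psi_\varepsilon.$$
For small $\varepsilon$, the matrices $e^{\pm vJ}$ are bounded on $[0,T]\times[x_0-1,x_0+1]$, uniformly in $x_0$. This is Lemma 2.2 if $\sigma=1$, and is trivial if $\sigma=-1$. The term $p_\varepsilon J$ cancels in the equation for $\Phi$, and we have
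$$\partial_x\Phi=zA\Phi,\qquad\partial_xA=2u_\varepsilon AJ,$$
$$\partial_t\Phi=\Big((-4z^3+2\sigma zu_\varepsilon^2)A-4z^2u_\varepsilon J-2z(\partial_xu_\varepsilon)AJ+e^{-vJ}R_\varepsilon e^{vJ}\Big)\Phi.$$

Let $\delta=c/\Lambda$. We choose $c\in(0,1]$, independent of $x_0,\Lambda,\varepsilon$, so small that
$$\|\Phi(t,x)\Phi(t,x_0)^{-1}-\mathrm{Id}\|\le\tfrac12\qquad\text{for }|x-x_0|\le\delta.$$
Consider the average
$$N_\varepsilon(t)=\int\phi_\delta(x-x_0)\Phi(t,x)\,dx=H_\varepsilon(t)\Phi(t,x_0).$$
Here $\|H_\varepsilon-\mathrm{Id}\|\le\frac12$, and $H_\varepsilon$ converges uniformly in $(t,z)$ by Lemma 2.2. In particular $\|\Phi(t,x)N_\varepsilon(t)^{-1}\|\le3$ on the support of the integrand.

Differentiate $N_\varepsilon$ in $t$, and integrate the term containing $\partial_xu_\varepsilon$ by parts. Using the formulas for $\partial_x\Phi$ and $\partial_xA$, together with $|\phi_\delta|\le C\Lambda$ and $|\phi_\delta'|\le C\Lambda^2$, we get
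$$\|N_\varepsilon'N_\varepsilon^{-1}\|\le C\Lambda^3\Big(1+\int_{x_0-1}^{x_0+1}u_\varepsilon^2\,dx\Big)+C\sup_{|x-x_0|\le1,\ |z|\le\Lambda}\|R_\varepsilon\|. \tag{3.2}$$
The right side converges in $L^1(0,T)$, and its last term tends to zero by (2.8).

Take $x_0=0$. By (3.2) and Gronwall's inequality, the $N_\varepsilon$ are bounded and equicontinuous in $t$ along any sequence $\varepsilon\to0$. They are holomorphic in $z$. Cauchy's estimates and the Arzelà–Ascoli theorem give a subsequence along which $N_\varepsilon$, and hence $\Psi_\varepsilon$, converges locally uniformly for $|z|<\Lambda$. A diagonal argument in $\Lambda$ yields $\Psi$.

Properties (i) and (ii) pass to the limit from $\Psi_\varepsilon$, because $U_\varepsilon$ and $V_\varepsilon$ are traceless and have both symmetries. For (iii), apply Gronwall's inequality to (3.2) with arbitrary $x_0$ and $\Lambda=1+|z|$. Then let $\varepsilon\to0$ and use (A1). ∎

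The bound in (iii) is uniform in $x$, which has the following consequence.

**Corollary 3.2.** *If $\Psi(0,\cdot,z)\xi$ is a left (right) Weyl solution for some $\xi\in\mathbb C^2$, then so is $\Psi(t,\cdot,z)\xi$ for every $t\in[0,T]$.*

## 4 Asymptotics of the Weyl solutions

Call $t\in[0,T]$ *regular* if $u(t)\in L^1_{\rm loc}$. Almost every $t$ is regular.

**Proposition 4.1.** *Fix a regular time $t$ and $x_0\in\mathbb R$. For $z\in\Sigma$, let $\psi=\Psi\xi$, where $\xi=\xi(z)$ is chosen so that $\psi(0,\cdot)$ is a left Weyl solution. As $z\to\infty$ in $\Sigma$,*
$$\log|\psi_1(t,x_0)|=\int\phi(x-x_0)\log|\psi_1(0,x)|\,dx-4t\operatorname{Re}z^3+o(|z|).$$

*Proof.* Write $\chi=\phi(\cdot-x_0)$ and $\Omega=[0,T]\times[x_0-1,x_0+1]$. By Corollary 3.2 and Lemma 2.1, $\psi_1$ has no zeros and $m=\psi_2/\psi_1$ satisfies $|m|\le\frac12$ on $[0,T]\times\mathbb R$. For fixed $z$, the corresponding quotient $m_\varepsilon$ for $\Psi_\varepsilon\xi$ is therefore defined on $\Omega$ for small $\varepsilon$ in our sequence, and converges uniformly to $m$.

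We first compute with the mollified quantities, omitting the index $\varepsilon$. By (3.1),
$$\partial_t\log\psi_1=-4z^3+j+Em+R_{11}+R_{12}m, \tag{4.1}$$
where
$$j=2\sigma zu^2-4z^2um-2zu_xm-u_{xx}m+2\sigma u^3m.$$
Let $n=m_x=u(\sigma-m^2)-2zm$. Then
$$\begin{aligned}-u_{xx}m&=-(um)_{xx}+(un)_x+u_xn,\\ u_xn&=\tfrac12\big(u^2(\sigma-m^2)\big)_x+u^2mn-2zu_xm,\\ u_xm&=(um)_x-un.\end{aligned}$$
Insert these identities in $j$ and use $2zm=u(\sigma-m^2)-n$. The result is
$$j=6z\,un+u^3m(3\sigma-m^2)+\Big(3un-\tfrac32u^2(\sigma-m^2)\Big)_x-(um)_{xx}. \tag{4.2}$$

Multiply (4.1) by $\chi$, integrate over $[0,t]\times\mathbb R$, and move the derivatives in (4.2) onto $\chi$. The resulting integrands are polynomials in $u_\varepsilon$ and $m_\varepsilon$, of degree at most three in $u_\varepsilon$. So we may let $\varepsilon\to0$, and the error terms vanish by (2.6) and (2.8). For the unmollified quantities this gives
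$$\begin{aligned}\int\chi\log\frac{|\psi_1(t,x)|}{|\psi_1(0,x)|}\,dx=-4t\operatorname{Re}z^3+\operatorname{Re}\int_0^t\!\!\int\Big(&(6z\chi-3\chi')un+\chi u^3m(3\sigma-m^2)\\&+\tfrac32\chi'u^2(\sigma-m^2)-\chi''um\Big),\end{aligned} \tag{4.3}$$
where again $n=u(\sigma-m^2)-2zm=\partial_xm$.

Now let $z\to\infty$ in $\Sigma$. By (2.5) and Young's inequality, $\|m\|_{L^2(\Omega)}=O(1/|z|)$. Hence $n$ is bounded in $L^2(\Omega)$. Since $n=\partial_xm$ and $m\to0$, it follows that
$$n\rightharpoonup0\quad\text{weakly in }L^2(\Omega). \tag{4.4}$$
The integral of $6z\chi un$ in (4.3) is therefore $o(|z|)$. The other terms of the double integral are $O(1)$.

Finally, $t$ is regular and $\phi$ is even, so the first equation in (2.4) gives
$$\int\chi\log|\psi_1(t,x)|\,dx=\log|\psi_1(t,x_0)|+O(1).\qquad∎$$

## 5 Proof of Theorem 1.5

Let $u$ and $\tilde u$ be admissible, with a common modulus $\omega$ and with $u(0)=\tilde u(0)$. A tilde marks the objects associated with $\tilde u$. We have $w(0,\cdot)=\tilde w(0,\cdot)$, and hence $\Psi(0,x,z)=\tilde\Psi(0,x,z)$.

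Fix a time $t$ which is regular for both solutions, and set
$$G(x,z)=\Psi(t,x,z)\tilde\Psi(t,x,z)^{-1}.$$
This matrix is entire in $z$, has determinant one, and has the symmetries of Proposition 3.1(ii). A $2\times2$ matrix of determinant one has the same norm as its inverse. So Proposition 3.1(iii) gives $\|G\|\le e^{C(1+|z|)^3}$. In Steps 1 and 2 the point $x$ is fixed.

*Step 1: $G$ has exponential type zero.* For $z\in\Sigma$, choose $\xi^l$ and $\xi^r$ which give a left and a right Weyl solution at time zero. The same vectors serve for both solutions. By Corollary 3.2 and Lemma 2.1,
$$\Psi(t,x,z)\,(\xi^l,\xi^r)=M\begin{pmatrix}\alpha&0\\0&\beta\end{pmatrix},\qquad M=\begin{pmatrix}1&m^r\\m^l&1\end{pmatrix},\qquad|m^l|,|m^r|\le\tfrac12,$$
with $\alpha\beta\ne0$, and likewise for $\tilde\Psi$. Hence
$$G=M\begin{pmatrix}\alpha/\tilde\alpha&0\\0&\beta/\tilde\beta\end{pmatrix}\tilde M^{-1}. \tag{5.1}$$

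Proposition 4.1 gives $\log|\alpha/\tilde\alpha|=o(|z|)$. Since $\det G=1$, the number $|\beta/\tilde\beta|$ is comparable to $|\tilde\alpha/\alpha|$. So $\log\|G\|=o(|z|)$ in $\Sigma$, and by symmetry in $-\Sigma$. By Lemma A.1, $G$ has exponential type zero.

*Step 2: $G$ is independent of $z$.* For imaginary $z$ the symmetries give $\bar G=JGJ^{-1}$, that is,
$$G=\begin{pmatrix}a&\sigma\bar c\\c&\bar a\end{pmatrix},\qquad|a|^2-\sigma|c|^2=1. \tag{5.2}$$
If $\sigma=-1$, the claim now follows from Lemma A.2.

Let $\sigma=1$ and $\operatorname{Re}z=K>0$. Take a left Weyl solution at time zero, and let $m$ and $\tilde m$ be the quotients of the components of its two evolutions at $(t,x)$. By Lemma 2.1(ii) and Corollary 3.2, estimate (2.5) applies to both. Since $t$ is regular, we can fix $K$ so large that $|m|,|\tilde m|\le\frac1{20}$ on the whole line $\operatorname{Re}z=K$.

The matrix $G$ maps $(1,\tilde m)^T$ to a multiple of $(1,m)^T$, so
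$$G_{21}+G_{22}\tilde m=m\,(G_{11}+G_{12}\tilde m).$$
Thus $|G_{21}|\le\frac18\|G\|$ on this line, and Lemma A.2 applies again.

*Step 3: conclusion.* The function $G=G(x)$ is locally absolutely continuous, and for every $z$
$$\partial_xG=(zD+u(t)J)\,G-G\,(zD+\tilde u(t)J).$$
Comparing $z=0$ and $z=1$ shows that $G$ commutes with $D$. By the symmetry $z\mapsto-z$, it also commutes with $J$. So $G$ is scalar, hence equal to $\pm\mathrm{Id}$, and by continuity it is independent of $x$. The displayed equation then gives $u(t)=\tilde u(t)$.

This holds for almost every $t$, and by continuity in $\mathcal D'$ for all $t$. Theorems 1.5 and 1.1 are proved. ∎

*Proof of Corollary 1.2.* By [7, 9, 12, 14], the solution map for smooth data extends continuously to a map $H^s(X)\to C([0,T],H^s(X))$. Since $H^{1/6}(X)\subset L^3(X)$, its values are weak solutions. Uniqueness follows from Theorem 1.1. ∎

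## 6 Proof of Theorem 1.3

For real $f\in L^2(\mathbb T)$, let $\Delta(z,f)=\operatorname{tr}Y(1,0)$ be the discriminant of (2.1) with $v'=f$. We recall why it determines the $L^2$ norm.

**Lemma 6.1.** *As $z\to+\infty$ along the real axis, $2z\,(\log\Delta(z,f)-z)\to\sigma\|f\|_{L^2(\mathbb T)}^2$.*

*Proof.* By Lemma 2.1(i), the left Weyl solutions span a space of dimension one. This space is invariant under complex conjugation and under translation by one. So $m$ is real and periodic, and (2.4) gives
$$\Delta=2\cosh\Big(z+\int_0^1fm\,dx\Big).$$
By (2.5), $m\to0$ uniformly and $zm$ is bounded in $L^2(\mathbb T)$. Therefore $2zm=f(\sigma-m^2)-\partial_xm$ converges weakly in $L^2(\mathbb T)$ to $\sigma f$. The claim follows. ∎

*Proof of Theorem 1.3.* It suffices to work on a compact subinterval of $I$, which we translate to $[0,T]$. Fix $z$. The matrices $Y_\varepsilon(x,y)$, $x,y\in[0,1]$, are bounded uniformly in $t$ and $\varepsilon$. For $\sigma=-1$ this is automatic, and for $\sigma=1$ it follows from the assumption on the primitive.

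Since $V_\varepsilon$ is periodic, taking the trace of (2.7) at $x=1$ gives
$$\Big|\frac d{dt}\Delta(z,u_\varepsilon(t))\Big|\le C_z\int_0^1|E_\varepsilon(t,x)|\,dx.$$
Let $\mathcal T$ be the set of times at which $u(t)\in L^2(\mathbb T)$. It has full measure. For $t\in\mathcal T$ we have $\Delta(z,u_\varepsilon(t))\to\Delta(z,u(t))$. By (2.6), $\Delta(z,u(t))$ is therefore constant on $\mathcal T$, and by Lemma 6.1 so is $\|u(t)\|_{L^2}$.

Continuity in $\mathcal D'$ and weak compactness now show that $\mathcal T=[0,T]$. Thus $u$ is weakly continuous in $L^2$ with constant norm, and hence strongly continuous.

Theorem 1.1 and the symmetry $(t,x)\mapsto(-t,-x)$ show that $u$ is determined by its value at one time. Finally, a distributional limit of a family bounded in $L^2$ lies in $L^2$. ∎

## 7 Proof of Theorem 1.4

In both cases the solution is continuous in $\mathcal D'$, so its $L^2_{\rm ul}$ bound holds at every time.

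**(i) The NLS equation.** We use the Lax pair
$$U=zD+P,\qquad V=i\big(2z^2D+2zP+DP_x-\sigma|u|^2D\big),\qquad P=\begin{pmatrix}0&u\\\sigma\bar u&0\end{pmatrix}.$$
For $u_\varepsilon$, the matrix $\partial_tU_\varepsilon-\partial_xV_\varepsilon+[U_\varepsilon,V_\varepsilon]$ is off-diagonal. Its entries have modulus $2\big|\phi_\varepsilon*(|u|^2u)-|u_\varepsilon|^2u_\varepsilon\big|$, which tends to zero locally in $L^1$.

Estimate (2.3) holds with $\omega(r)=Cr^{1/2}$. Hence Lemma 2.1(i) holds too, as its proof used nothing else. The matrix $P_\varepsilon-P$ has a primitive of size $O(\varepsilon^{1/2})$. So integration by parts in
$$Y_\varepsilon(x,y)-Y(x,y)=\int_y^xY_\varepsilon(x,s)(P_\varepsilon-P)(s)\,Y(s,y)\,ds$$
shows that $Y_\varepsilon\to Y$ locally uniformly in all variables. We thus obtain (3.1), with a remainder satisfying (2.8).

Put $N_\varepsilon=\int\phi_\delta(x-x_0)\Psi_\varepsilon\,dx$ with $\delta=c/\Lambda$. One integration by parts in the term containing $\partial_xP_\varepsilon$ gives (3.2). Proposition 3.1 and Corollary 3.2 follow as before, with the symmetries replaced by
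$$\Psi(t,x,-\bar z)=J\,\overline{\Psi(t,x,z)}\,J^{-1}. \tag{7.1}$$

For a left Weyl solution we now have $n=\partial_xm=\sigma\bar u-um^2-2zm$. The analogue of (4.1)–(4.2), obtained by the same passage to the limit, is
$$\partial_t\log\psi_1=2iz^2+i\big(-2un-u^2m^2+\partial_x(um)\big).$$
Here we use a continuous branch of the logarithm on $[0,T]\times\mathbb R$. Estimate (2.5) remains valid. It shows that, as $z\to\infty$ in $\Sigma$, $m\to0$ uniformly and (4.4) holds. Hence
$$\log\psi_1(t,x_0)=\int\phi(x-x_0)\log\psi_1(0,x)\,dx+2iz^2t+o(1).$$

For two solutions with the same datum, we therefore have $\alpha/\tilde\alpha\to1$ in (5.1). So $G$ is bounded in $\pm\Sigma$, and it is independent of $z$ by Lemma A.1. Letting $z\to\infty$ in $G(1,\tilde m)^T=(\alpha/\tilde\alpha)(1,m)^T$ shows that the first column of $G$ is $(1,0)^T$. By (7.1), $G=\mathrm{Id}$. Thus $\Psi=\tilde\Psi$ and $u=\tilde u$.

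**(ii) The KdV equation.** We reduce to Theorem 1.1 by the Miura map. Fix $k\ge2$, large in terms of the $L^2_{\rm ul}$ bounds of the two solutions. At each time, $v\mapsto(\partial_x+2k)^{-1}(q-v^2)$ is a contraction of the unit ball of $L^\infty(\mathbb R)$. Its fixed point solves
$$\partial_xv+2kv+v^2=q.$$
Subtracting two such equations gives
$$|v_1-v_2|\le\mathcal K|q_1-q_2|,\qquad\mathcal Kf(x)=\int_{-\infty}^xe^{-2(k-1)(x-y)}f(y)\,dy. \tag{7.2}$$

Let $v_\varepsilon$ correspond to $q_\varepsilon=\phi_\varepsilon*q$. By (7.2), $v_\varepsilon\to v$ at every point. The function $q_\varepsilon$ and all its $x$-derivatives are bounded and uniformly Lipschitz in $t$. By (7.2) and the Riccati equation, the same holds for $v_\varepsilon$. Set
$$F_\varepsilon=\partial_tv_\varepsilon+\partial_x^3v_\varepsilon-6(v_\varepsilon^2+2kv_\varepsilon)\partial_xv_\varepsilon,\qquad E_\varepsilon=3\big(\phi_\varepsilon*(q^2)-q_\varepsilon^2\big).$$
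Miura's identity reads
$$(\partial_x+2k+2v_\varepsilon)F_\varepsilon=\partial_tq_\varepsilon+\partial_x^3q_\varepsilon-6q_\varepsilon\partial_xq_\varepsilon=\partial_xE_\varepsilon.$$
Solving for the bounded function $F_\varepsilon-E_\varepsilon$ yields
$$|F_\varepsilon|\le|E_\varepsilon|+2(k+1)\mathcal K|E_\varepsilon|.$$

The functions $E_\varepsilon(t)$ are uniformly bounded in $L^1$ on unit intervals, and $E_\varepsilon\to0$ locally in $L^1$. So $F_\varepsilon\to0$ locally in $L^1$. Consequently $k+v(t,x+6k^2t)$ is a bounded weak solution of the defocusing mKdV equation, with initial datum $k+v(0,\cdot)$ determined by $q(0)$. By Theorem 1.1, $v$ is determined by $q(0)$, and hence so is $q$. ∎

## Appendix A. Entire functions

An entire matrix function $G$ has *exponential type zero* if $\log^+\|G(z)\|=o(|z|)$. We use two classical consequences of the Phragmén–Lindelöf principle [4]:

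- An entire function of order less than $\pi/\theta$ which is bounded on the sides of a sector of opening $\theta$ is bounded in that sector.
- An entire function of exponential type zero which is bounded on a line is constant.

**Lemma A.1.** *Let $G$ be entire with $\|G(z)\|\le e^{C(1+|z|)^3}$. If $\log^+\|G\|=o(|z|)$ in $\pm\Sigma$, then $G$ has exponential type zero. If $G$ is bounded in $\pm\Sigma$, then it is constant.*

*Proof.* The two remaining sectors have opening $\pi/5$, and $3<5$. For the first claim, apply the first fact to $G(z)e^{\pm i\eta z}$ in the upper and lower sector, with $\eta>0$ arbitrary. For the second, take $\eta=0$ and use Liouville's theorem. ∎

**Lemma A.2.** *Let $G$ be entire of exponential type zero and of the form (5.2) on $i\mathbb R$. If $\sigma=1$, assume also that $|G_{21}|\le\frac18\|G\|$ on a line $\operatorname{Re}z=K>0$. Then $G$ is constant.*

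*Proof.* It suffices to bound $G$ on $i\mathbb R$. If $\sigma=-1$, then $G$ is unitary there. Let $\sigma=1$, so that $\|G\|=|a|+|c|$ on $i\mathbb R$.

Put $\eta=1/(64K)$, and for $0<\delta\le\eta$ consider
$$g_\delta(z)=\|G(z)\|\,e^{-\eta|\operatorname{Re}z|-\delta|\operatorname{Im}z|}.$$
This function tends to zero at infinity and is subharmonic in each open quadrant. So it attains its maximum at a point $z_0$ on one of the two axes. If $z_0$ is real, the maximum is at most
$$C_0=\sup_{z\in\mathbb R}\|G(z)\|e^{-\eta|z|}<\infty.$$

Suppose $z_0$ is imaginary. Maximality gives $\|G(z_0+\zeta)\|\le\|G(z_0)\|e^{2\eta|\zeta|}$ for all $\zeta$. The Schwarz lemma on the disc $|\zeta|\le1/(2\eta)$ then yields
$$\|G(z_0+K)-G(z_0)\|\le2(e+1)\eta K\,\|G(z_0)\|\le\tfrac18\|G(z_0)\|.$$
By the hypothesis at $z_0+K$, the entries of $G(z_0)$ satisfy
$$|c|\le\big(\tfrac18+\tfrac9{64}\big)\|G(z_0)\|\le\tfrac13(|a|+|c|).$$
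So $|c|\le|a|/2$. Together with $|a|^2-|c|^2=1$, this gives $\|G(z_0)\|\le2$.

In both cases $g_\delta\le\max(2,C_0)$ on $\mathbb C$. This bound does not depend on $\delta$, and letting $\delta\to0$ bounds $G$ on $i\mathbb R$. ∎

## Appendix B. Nonuniqueness below $H^{1/6}$

Call a real function $u\in C([0,T],L^2(\mathbb T))$ a *series solution* of (1.1) if, for each $l\in\mathbb Z$, the series
$$S_l(u)=\sum_{a+b+c=l}\hat u_a\hat u_b\hat u_c$$
converges absolutely, uniformly in $t$, and
$$\partial_t\hat u_l=2\pi il\,\big((2\pi l)^2\hat u_l+2\sigma S_l(u)\big).$$
In $C([0,T],H^{1/6})$, series solutions and weak solutions are the same. Indeed, the function with Fourier coefficients $|\hat u_l|$ then also lies in $C([0,T],H^{1/6})\subset C([0,T],L^3)$.

**Proposition B.1.** *There is a nonzero series solution with $u(0)=0$ which belongs to $C([0,T],H^s(\mathbb T))$ for every $s<1/6$.*

*Proof.* Let $u$ be a real trigonometric polynomial of degree at most $K$, with mean zero and coefficients in $C_c^\infty(0,T)$. For $l\ge1$ define the defect
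$$\rho_l(u)=\frac{\partial_t\hat u_l}{2\pi il}-(2\pi l)^2\hat u_l-2\sigma S_l(u).$$

We first correct a single mode $1\le k\le K$. Let $g=\rho_k(u)/(6\sigma)$, and choose a real $\chi\in C_c^\infty(0,T)$ equal to one on the support of $g$. With $L=10K$ and $n$ large, set
$$v=2n^{-2/3}\operatorname{Re}\Big(\chi\sum_{10n<a\le11n}e^{2\pi iLax}+g\sum_{20n<c\le22n}e^{2\pi i(k-Lc)x}\Big).$$
The frequencies of $v$ lie outside $[-K,K]$, and $\sup_t\|v\|_{H^s}=O(n^{s-1/6})$.

For $0\le l\le K$, the new terms of $S_l(u+v)$ are as follows. We measure each term by its supremum in $t$.

- There is no term with exactly one factor from $v$.
- The terms with exactly two factors from $v$ have total size $O(n^{-1/3})$.
- In a term with three factors from $v$, the multiples of $L$ must cancel. This forces a relation $a+a'=c$, and $l=k$. There are $3n^2$ such terms, each equal to $n^{-2}g$.

Hence $\rho_k(u+v)\to0$ uniformly as $n\to\infty$, while $\rho_l(u+v)\to\rho_l(u)$ for the other $l\le K$. The new terms of $S_l$ have total size $o(1)$ if $l\ne k$, and $\frac12\sup_t|\rho_k(u)|+o(1)$ if $l=k$.

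Start from a nonzero $u^0$, and let $(k_j)$ take every positive integer value infinitely often. Obtain $u^j$ from $u^{j-1}$ by correcting the mode $k_j$, with $K\ge\max(j,k_j,\deg u^{j-1})$. Choose $n$ so large that all the errors above, as well as $\sup_t\|v\|_{H^{1/6-1/j}}$, are at most $2^{-j}$.

Then $u^j$ converges in $C([0,T],H^s)$ for every $s<1/6$. The limit $u$ vanishes at $t=0$ and retains the nonzero coefficients of $u^0$.

Fix $l\ge1$. If the mode $l$ is corrected at a step $j\ge l$, its defect stays below $2^{1-j}$ until its next correction. So $\rho_l(u^j)\to0$ uniformly, and the sizes of all terms of $S_l(u)$ are summable. The latter also holds for $l=0$. Each coefficient $\hat u^j_l$ is eventually independent of $j$, so $u$ is a series solution. ∎
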